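\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\vs}{\varsigma}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Periodic solutions of prescribed energy for the nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every positive energy level of
$$u_{tt}-u_{xx}+f(u)=0,\qquad u(t,0)=u(t,\pi)=0,$$
carries infinitely many geometrically distinct periodic orbits of class $C^1$. The function $f$ is odd, analytic near the origin, and satisfies $f'''(0)\ne0$. For the cubic string this is the infinite dimensional counterpart of the theorem of Weinstein and Rabinowitz on convex energy surfaces. No energy has to be excluded because of small divisors.

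\medskip
\noindent\textbf{Keywords:} nonlinear wave equation, periodic orbits, prescribed energy, strongly indefinite functional, small divisors, multiplicity of solutions.

\noindent\textbf{AMS Subject Classification:} 35B10, 35L71, 37K55, 58E05
\end{abstract}

\section{Introduction}

The nonlinear wave equation
\begin{equation}\label{eq}
u_{tt}-u_{xx}+f(u)=0,\quad (t,x)\in\R\times(0,\pi),\qquad u(t,0)=u(t,\pi)=0,
\end{equation}
describes a string with fixed ends under a nonlinear restoring force, and also a scalar field in a cavity. The standard examples are the \emph{cubic string} $f(u)=u^3$ and the \emph{Klein--Gordon equation} $f(u)=mu\pm u^3$. It is a Hamiltonian system with energy
$$H=\int_0^\pi \frac12u_t^2+\frac12u_x^2+F(u)\,dx,\qquad F(u):=\int_0^uf(s)\,ds .$$

Periodic orbits of a Hamiltonian system may be sought with a given period or with a given energy. In $\R^{2n}$, Weinstein \cite{W} and Rabinowitz \cite{R2} proved that each compact convex, respectively star-shaped, energy surface carries a periodic orbit, and Viterbo \cite{V} extended this to surfaces of contact type. The energy surfaces of the cubic string bound convex subsets of $H^1_0(0,\pi)\times L^2(0,\pi)$. Does each of them carry a periodic orbit? We answer this question under the following assumptions.
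\begin{enumerate}
\item[(F1)] $f$ is odd and is the sum of a real power series converging for $|u|<r_0$.
\item[(F2)] $f'''(0)\neq0$.
\end{enumerate}
By a \emph{solution} of \eqref{eq} we mean a function $u\in C^1(\R\times[0,\pi])$ with $|u|<r_0$ which vanishes for $x\in\{0,\pi\}$ and satisfies the equation in the sense of distributions.

The variational theory of \eqref{eq} starts with Rabinowitz \cite{R1}; see also \cite{BCN} and the survey \cite{Br}. It prescribes a period in $\pi\mathbb{Q}$ and does not control the energy. The perturbative theory of Kuksin \cite{K}, Wayne \cite{Wa} and Craig and Wayne \cite{CW} gives families of small periodic solutions. The completely resonant case $f'(0)=0$ was treated by Bambusi and Paleari \cite{BP}, by Gentile, Mastropietro and Procesi \cite{GMP} and by Berti and Bolle \cite{BB}. Because of small divisors these families are parametrized by Cantor sets. Their energies may fill a set of large measure, but countably many nowhere dense sets cannot cover an interval.

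Closest to the present paper is the work of Ficek and Maliborski \cite{FM1}. They found numerically that \emph{branches}, along which a high mode grows, leave the Cantor family of the cubic string. In \cite{FM2} they proved with computer assistance that two such solutions exist at the frequency $69/40$. See \cite{AK} for earlier computer-assisted results and \cite{FM3} for the wave equation on $\mathbb{S}^3$. As far as we know, the question above has remained open for all non-integrable equations \eqref{eq}, even for small energies.

We prove the following.

\begin{Th}\label{Th1}
Assume (F1) and (F2). For every $E>0$, problem \eqref{eq} has a nonstationary time-periodic solution whose energy equals $E$ at all times.
\end{Th}

\begin{Th}\label{Th2}
Assume (F1) and (F2), and let $M$ be a positive integer with $M^2>4|f'(0)|$. For every $E>0$ there is a sequence $(u_\nu)$ of nonstationary periodic solutions of energy $E$ such that $\sup|u_\nu|$ decreases strictly to $0$ and the minimal periods tend to $2\pi/M$. In particular these solutions are geometrically distinct, i.e. no two of them differ by a time translation or a sign.
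\end{Th}

The energy need not be small, and $f$ need not be monotone. On the other hand, we do not prescribe the exact period, and we do not claim that the solutions are of class $C^2$.

Our approach has some resemblance to that of Bieganowski and Mederski \cite{BM}, who studied a strongly indefinite Schr\"odinger problem with a nonlinearity of mixed type. Outside a set $K$ their nonlinearity behaves like a linear term $\Theta u$, and there they only require a non-resonance condition for the operator shifted by $\Theta$. They eliminate an infinite dimensional part of the space, and the reduced functional has to be super-quadratic only on a subspace $\cQ$ of functions supported in $K$.

In our setting the analogous set $K$ lies in \emph{frequency space}. Near a periodic solution $u$, the nonlinearity acts on high modes essentially as multiplication by the mean value $\Theta$ of $f'(u)$. We move the frequency slightly, so that the shifted wave operator is non-resonant outside a set $K$ of four high modes. After the other modes are eliminated, the reduced functional on the corresponding line $\cQ$ has a nonzero quartic term. Its nontrivial critical point is a new periodic solution. This solution is uniformly close to $u$, and its energy exceeds that of $u$ by a prescribed amount, up to an arbitrarily small error. Infinitely many such steps give the energy $E$ exactly. In \cite{BM} the elimination rests on concavity. Here it rests on a non-resonance estimate, and the minimax theorems of \cite{BM} are not used.

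Two points make the iteration possible. First, the frequency is \emph{rational} at every step, and we choose it so that all divisors can be computed. Second, the quartic coefficient contains the reaction of all modes excited before, and it could vanish. We show that it is governed by a single number $\tau$, which changes by the rule $\tau\mapsto\tau/(1+4\tau)$ and therefore stays positive.

Some ingredients come from elsewhere. Estimating products of two neighbouring divisors is a device of \cite{BB}. Successive rational approximation goes back to Anosov and Katok \cite{AnK}. Filling an energy deficit by fast oscillations is familiar from convex integration \cite{DS}, although here every step is an exact solution.

Section \ref{sec:lin} contains the abstract linear theory. In Section \ref{sec:Q} we state the inductive step and construct $\cQ$, and in Section \ref{sec:ver} we verify the abstract assumptions. The reduced functional is computed in Section \ref{sec:red}, and the theorems are proved in Section \ref{sec:proof}. Appendix \ref{sec:app} provides the starting point when $f'(0)=0$.

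\section{Linear theory and continuation}\label{sec:lin}

Let $\T^2=(\R/2\pi\Z)^2$, with variables $y=(y_1,y_2)$ and frequencies $k=(l,j)\in\Z^2$. We write $\la h\ra$ for the mean value and put $\la h,v\ra:=\la hv\ra$. Functions of $k$ act as Fourier multipliers. Let $\cA^r$ be the Banach algebra with the norm
$$\|h\|_r:=\sum_k(1+|k|)^r|\wh h(k)|,$$
and put $\cA:=\cA^0$. Let $X\subset\cA$ consist of the real functions that are even in $y_1$ and odd in $y_2$.

We consider operators $A_i=\lambda_i-W_i$, $i\in\mathbb{N}$, with the following data.
\begin{itemize}
\item The symbol $\lambda_i$ is real and even in $l$ and in $j$.
\item The real function $W_i$ is even in each variable, and $W_i\to W$ in $\cA$. We put $\Theta_i:=\la W_i\ra$ and assume $\Theta:=\la W\ra\ne0$.
\item The set $K_i\subset\Z^2$ is finite, possibly empty, and invariant under sign changes of $l$ and $j$. Moreover $\inf_{K_i}|k|\to\infty$. The projection $\Pi_i$ removes the frequencies in $K_i$.
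\item Either $N_i=\infty$ for all $i$, or $N_i\to\infty$ and $(W_i)$ is bounded in $\cA^2$.
\end{itemize}
Fix $L_0\geq1$. Put $d_i(k):=|\lambda_i(k)-\Theta_i|$ for $|k|>L_0$ and $d_i(k):=1+|\lambda_i(k)-\Theta_i|$ otherwise, and let
$$\|h\|_\pm:=\sum_{k\notin K_i}(1+|k|/N_i)\,d_i(k)^{\pm1/2}|\wh h(k)| .$$
The space $X_\pm$ consists of the Fourier series with the symmetries of $X$, with no frequency in $K_i$, and with finite norm $\|\cdot\|_\pm$.

In the next conditions $i$ is large, and $k$, $k+e$ range over the frequencies outside $K_i$ of modulus greater than $L_0$.
\begin{itemize}
\item[(N1)] $d_i(k)\ge c/|k|$ for some $c>0$.
\item[(N2)] There are $R_i\in(0,\infty]$ such that $d_i(k)d_i(k+e)\ge\Theta^2/9$ for $0<|e|\le R_i$, and $\sum_{|e|>R_i}(1+|e|)|\wh W_i(e)|=o(\inf_kd_i(k))$.
\item[(N3)] There is a set $Z\subset\Z^2\setminus\{0\}$ with $\sum_{e\in Z}|\wh W(e)|<|\Theta|/8$ such that, for each $e\notin Z\cup\{0\}$, we have $d_i(k)d_i(k+e)\to\infty$ as $\min\{i,|k|\}\to\infty$.
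\end{itemize}
Note that (N1) and (N2), with $R_i=\infty$, follow from
\begin{itemize}
\item[(N0)] $K_i=\emptyset$, $N_i=\infty$ and $d_i(k)\ge|\Theta|/3$.
\end{itemize}
The last condition concerns the limit operator.
\begin{itemize}
\item[(N4)] There is a set $\Lambda\subset\Z^2$ such that $\lambda_i(k)\to\lambda(k)\in\R$ on $\Lambda$ and $|\lambda_i(k)|\to\infty$ off $\Lambda$. The numbers $|\lambda(k)-\Theta|$, for $k\in\Lambda$ and $|k|>L_0$, are bounded away from $0$. For $v=0$ the problem
\begin{equation}\label{limit}
h\in X,\qquad \wh h=0\ \text{ off }\Lambda,\qquad \lambda\wh h-\wh{Wh}=\wh v\ \text{ on }\Lambda
\end{equation}
has only the zero solution.
\end{itemize}

\begin{Lem}\label{high}
Assume (N1)--(N3). There is $L\ge L_0$ such that, for large $i$, the compression of $A_i$ to the frequencies $k\notin K_i$ with $|k|>L$ is an isomorphism from the norm $\|\cdot\|_+$ to the norm $\|\cdot\|_-$. Its inverse has norm at most $2$. No symmetry of the functions is needed here.
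\end{Lem}

\begin{proof}
On these frequencies $\lambda_i-\Theta_i$ is an isometry. The norm of $W_i-\Theta_i$ is at most
$$\sup_k\sum_{e\ne0}\Big(1+\frac{|e|}{N_i}\Big)\frac{|\wh W_i(e)|}{\sqrt{d_i(k)d_i(k+e)}},$$
where $k$ and $k+e$ belong to the frequencies considered. By (N2) the terms with $|e|>R_i$ contribute $o(1)$, and in the other terms the denominator is at least $|\Theta|/3$. Hence the terms with $e\in Z$ contribute at most $3/8+o(1)$. Those outside a suitable fixed finite set contribute at most $1/20+o(1)$. By (N3), the remaining terms contribute at most $1/20$ if $L$ and $i$ are large. The total is less than $1/2$, and the Neumann series converges.
\end{proof}

\begin{Lem}\label{inv}
Assume (N1)--(N4), and let $(W_i)$ be bounded in $\cA^2$. For large $i$ the operator $\Pi_iA_i:X_+\to X_-$ has an inverse $G_i$ whose norm is bounded independently of $i$.

If $v_i\to v$ and $v_i'\to v'$ in $X$, and both sequences are bounded in $\cA^2$, then \eqref{limit} has a unique solution $Gv$ and
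$$\la G_i\Pi_iv_i,v_i'\ra\to\la Gv,v'\ra .$$
\end{Lem}

\begin{proof}
By (N1), for $v\in\cA^2$, $h\in X_+$ and $R\geq1$ we have
\begin{equation}\label{tail}
\|v\|_-\le C\|v\|_2,\qquad \sum_{|k|>R}|\wh h(k)||\wh v(k)|\le CR^{-1}\|h\|_+\|v\|_2 .
\end{equation}
We apply this to the products of $W_i$ with fixed exponentials. It shows that the blocks of $A_i$ linking the frequencies $|k|\le L$ with the others are uniformly bounded. By Lemma \ref{high}, $\Pi_iA_i$ is therefore a finite rank perturbation of an isomorphism, and
\begin{equation}\label{apriori}
\|h\|_+\le C\Big(\|A_ih\|_-+\max_{|k|\le L}|\wh h(k)|\Big),\qquad h\in X_+ .
\end{equation}
For the finitely many terms with $|k|\le L$ on the left we have used
$$d_i(k)|\wh h(k)|\le|\wh h(k)|+|\wh{A_ih}(k)|+|((W_i-\Theta_i)h)^\wedge(k)| .$$

Suppose that $\|h_i\|_+=1$ and $\|A_ih_i\|_-\to0$ along a subsequence. We may assume that the Fourier coefficients of $h_i$ converge to those of some $h$. By (N4) and Fatou's lemma, $h\in X$ and $\wh h=0$ off $\Lambda$. By \eqref{tail} we can pass to the limit in the equation at each $k\in\Lambda$, so $h$ solves \eqref{limit} with $v=0$. But $h\neq0$ by \eqref{apriori}, which contradicts (N4). Thus $\Pi_iA_i$ is uniformly bounded from below. Having index zero, it is invertible.

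In the same way, every coefficientwise limit of the bounded sequence $G_i\Pi_iv_i$ solves \eqref{limit}, and this solution is unique. The last assertion now follows from \eqref{tail}.
\end{proof}

In the next two lemmas the $f_i$ are odd real power series. They converge uniformly to $f_\infty$ on a complex disc centred at $0$ of radius greater than $\|u\|_0$.

\begin{Lem}\label{reg}
Let $u_i\to u$ in $X$ and $\lambda_iu_i=f_i(u_i)$. Assume that (N0) and (N3) hold with $W_i=f_i'(u_i)$. Then, after finitely many terms are discarded, $(u_i)$ is bounded in every $\cA^r$.
\end{Lem}

\begin{proof}
Lemma \ref{high} and (N0) give
\begin{equation}\label{apriori0}
\|h\|_0\le C\Big(\|A_ih\|_0+\max_{|k|\le L}|\wh h(k)|\Big)\qquad\text{whenever } h,\,A_ih\in\cA .
\end{equation}
Put $\delta h:=(h(\cdot+\theta)-h)/|\theta|$. Then $A_i\delta u_i=\epsilon\,\delta u_i$, where $\|\epsilon\|_0\to0$ as $\theta\to0$ with $i$ fixed. So $\|\delta u_i\|_0\le C$ for small $\theta$, and $(u_i)$ is bounded in $\cA^1$ by Fatou's lemma.

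Suppose that $(u_i)$ is bounded in $\cA^r$, $r\ge1$, and let $h$ be a derivative of $u_i$ of order $r$. By the chain rule $v:=A_ih$ is bounded in $\cA^1$. Therefore
$$A_i\delta h=\delta v+(\delta W_i)\,h(\cdot+\theta)$$
is bounded in $\cA$, and \eqref{apriori0} bounds $(u_i)$ in $\cA^{r+1}$.
\end{proof}

\begin{Lem}\label{cont}
Let $u\in X$ be smooth and $W=f_\infty'(u)$. Assume that (N0), (N3) and (N4) hold for every sequence $W_i\to W$, and that $\|\lambda_iu-f_i(u)\|_-\to0$ when $W_i=W$. Then for large $i$ there are solutions $u_i\in X$ of $\lambda_iu_i=f_i(u_i)$ such that $u_i\to u$ in every $\cA^r$.
\end{Lem}

\begin{proof}
Let $G_i=(\lambda_i-W)^{-1}$ be given by Lemma \ref{inv}. By (N0) the embeddings $X_+\subset X\subset X_-$ are uniformly bounded. Hence
$$h\mapsto G_i\big[f_i(u+h)-f_i(u)-Wh\big]-G_i\big[\lambda_iu-f_i(u)\big]$$
is a contraction of a small ball in $X_+$ for large $i$, and its fixed point $h_i$ tends to $0$. Put $u_i:=u+h_i$ and apply Lemma \ref{reg}.
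\end{proof}

\section{Variational setting and construction of $\cQ$}\label{sec:Q}

For $\omega>0$ let
$$\lambda_\omega(k):=\omega^2l^2-j^2=\xi(k)\eta(k),\qquad \xi(k):=\omega l+j,\qquad\eta(k):=\omega l-j .$$
Let $u\in X\cap\cA^1$ with $\|u\|_0<r_0$. The function $u(\omega t,x)$ solves \eqref{eq} if
\begin{equation}\label{eqw}
\lambda_\omega u=f(u).
\end{equation}
This is the Euler--Lagrange equation of the strongly indefinite functional
$$\cJ_\omega(u):=\tfrac12\la\lambda_\omega u,u\ra-\la F(u)\ra .$$
The energy of a smooth solution is constant in time and equals
$$H(\omega,u):=\pi\big\la\tfrac12\omega^2(\partial_1u)^2+\tfrac12(\partial_2u)^2+F(u)\big\ra .$$

To a solution $u\in X$ of \eqref{eqw} with $\|u\|_0<r_0$ we attach
$$W:=f'(u),\quad S:=f''(u),\quad \Theta:=\la W\ra,\quad \rho:=\la f'''(u)\ra,\quad A:=\lambda_\omega-W .$$
We also put $Z_\omega:=\{k\neq0:\lambda_\omega(k)=0\}$. We call $(\omega,u)$ a \emph{seed} if $\omega$ is rational and the following conditions hold.
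\begin{itemize}
\item[(S1)] $0<4|\Theta|<\omega$ and $\sum_{k\in Z_\omega}|\wh W(k)|<|\Theta|/8$.
\item[(S2)] The equation $Ah=0$ has only the zero solution in $X$.
\item[(S3)] $\rho\ne0$ and $\tau:=-1-\chi/\rho\notin[-\frac14,0]$, where $\chi:=\la A^{-1}S,S\ra$.
\end{itemize}
Lemma \ref{first} below shows that (S1) and (S2) make $u$ smooth and $A^{-1}S$ well defined. Condition (S1) makes the second variation of $\cJ_\omega$ definite on the high frequency part of the kernel of $\lambda_\omega$. Condition (S3) will give the quartic term on $\cQ$. The inductive step is the following.

\begin{Prop}\label{step}
Let $(\omega_0,u_0)$ be a seed and $D>0$. There is a sequence of seeds $(\omega,u)$, indexed by primes $q\to\infty$, such that
$$\omega\to\omega_0,\qquad\|u-u_0\|_0\to0,\qquad H(\omega,u)\to H(\omega_0,u_0)+D,$$
$$\limsup\|u-u_0\|_1\le2(1+\omega_0^{-1})\sqrt D .$$
Moreover, $\wh u(k)\ne0$ for some $k$ with $l=q^5$.
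\end{Prop}

Fix $(\omega_0,u_0)$. The quantities attached to it carry the index $0$. Write $\omega_0=p_0/q_0$ in lowest terms, and let $\vs$ be the sign of $\Theta_0$. By Dirichlet's theorem there are infinitely many primes $q$ for which
$$qp_0-pq_0=\vs$$
has an integer solution $p$. From now on all limits are taken as $q\to\infty$ through these primes. Put
$$\omega_1:=p/q,\qquad n:=q^4,\qquad N:=nq,\qquad k_*:=(nq,np),\qquad K:=\{(\pm nq,\pm np)\},$$
$$\phi:=2\cos(nqy_1)\sin(npy_2),\qquad\cQ:=\R\phi .$$
The line $\cQ$ consists of the elements of $X$ with frequencies in $K$. We have $\la\phi^2\ra=1$ and $\la\phi^4\ra=9/4$. The projection $\Pi$ removes the frequencies in $K$.

\begin{Lem}\label{arith}
There is $L_0$ such that $\vs\lambda_\omega(k)\notin(0,\omega/2)$ for $|k|>L_0$, $\omega\in\{\omega_0,\omega_1\}$ and large $q$. Consequently $|\lambda_\omega(k)-\theta|\ge|\theta|$ for these $k$ and $\omega$, and for all $\theta$ close to $\Theta_0$.
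\end{Lem}

\begin{proof}
For $\omega_0$ we have either $\lambda_{\omega_0}(k)=0$ or $|\lambda_{\omega_0}(k)|\ge c|k|$. For $\omega_1$ we may assume $l,j\ge0$. We may also assume $l\ge q_0$, since otherwise $|\lambda_{\omega_1}(k)|$ is large.

Suppose $\vs\lambda_{\omega_1}(k)>0$, that is, $a:=\vs(pl-qj)\ge1$. The integer $a_0:=\vs(p_0l-q_0j)$ satisfies $qa_0-q_0a=l$. Hence $a_0\ge1$ and $q_0a\ge q-l$. If $l\ge q/2$, then $la\geq q/2$. If $l<q/2$, then $la\ge q_0a\ge q/2$. In both cases $\vs\lambda_{\omega_1}(k)\ge\omega_1la/q\ge\omega_1/2$. The last assertion follows from $4|\Theta_0|<\omega_0$.
\end{proof}

\section{Verification of (N0)--(N4)}\label{sec:ver}

Fix $e\notin Z_{\omega_0}\cup\{0\}$. For $\omega$ close to $\omega_0$ and large $|k|$ we claim that
\begin{equation}\label{pair}
\max\{|\lambda_\omega(k)|,|\lambda_\omega(k+e)|\}\ge c_e|k|,\qquad c_e>0 .
\end{equation}
Indeed, $\xi(e)$ and $\eta(e)$ are bounded away from $0$. If, say, $|\xi(k)|\ge|\eta(k)|$, then both $|\xi(k)|$ and $|\xi(k+e)|$ are of order $|k|$. At the same time one of $|\eta(k)|$, $|\eta(k+e)|$ is at least $|\eta(e)|/2$.

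The next lemma uses only (S1) and (S2).

\begin{Lem}\label{first}
The function $u_0$ is smooth, and $A_0h=v$ has a unique solution $h\in X$ for every smooth $v\in X$. For large $q$ there is $u_1\in X$ with $\lambda_{\omega_1}u_1=f(u_1)$, and $u_1\to u_0$ in every $\cA^r$.
\end{Lem}

\begin{proof}
Let $\lambda_i=\lambda_{\omega_0}$ or $\lambda_i=\lambda_{\omega_1}$, and let $W_i\to W_0$. Condition (N0) follows from Lemma \ref{arith}. Condition (N3), with $Z=Z_{\omega_0}$, follows from (S1), \eqref{pair} and (N0). Condition (N4), with $\Lambda=\Z^2$, follows from (S2) and Lemma \ref{arith}.

Lemmas \ref{reg} and \ref{inv}, applied to constant sequences, give the first assertion. Since $\lambda_{\omega_1}u_0-f(u_0)=(\omega_1^2-\omega_0^2)l^2u_0\to0$, Lemma \ref{cont} gives the second.
\end{proof}

The quantities attached to $u_1$ carry the index $1$. We now move the frequency from $\omega_1$ to a value $\omega$ at which $K$ is almost resonant. Define $\kappa$, $\zeta$ and $\alpha$ by
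$$\kappa:=\omega^2-\omega_1^2=\frac{\Theta_1+\zeta}{N^2},\qquad\omega-\omega_1=\frac1{q^2\alpha}.$$
Then $\lambda_\omega=\lambda_{\omega_1}+\kappa l^2$ and $\lambda_\omega(k_*)=\Theta_1+\zeta$. We always assume
\begin{equation}\label{near}
|\zeta|\le n^{-3/2},
\end{equation}
so that $|\alpha|$ is of order $n^2$.

Let $\vartheta:=\Theta_1/(2\omega_1)$. Since $|\vartheta|<1/2$, one of the numbers $b\in\{q^3,q^3+1\}$ satisfies $\dist(b\vartheta,\Z)\ge|\vartheta|/2$. For this $b$,
\begin{equation}\label{b}
\dist\big(\Theta_1,\,2\omega_1b^{-1}\Z\big)\ge|\Theta_1|/(2b).
\end{equation}
Choose an integer $l'$ with $pl'\equiv-1\pmod q$. We call $\omega$ \emph{admissible} if \eqref{near} holds and
$$\alpha\in l'/q+b^{-1}\Z .$$
Admissible frequencies are rational. Consecutive admissible values of $\zeta$ differ by
\begin{equation}\label{mesh}
O(b^{-1}n^{-2})=o(N^{-2}).
\end{equation}

\begin{Lem}\label{div}
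Let $q$ be large and put $d(k):=|\lambda_\omega(k)-\Theta_1|$.
\begin{itemize}
\item[(i)] Assume \eqref{near}. If $|l|\ge N/2$, $|\lambda_\omega(k)|\le5|\Theta_1|$ and $0<|e|\le q^{2/3}$, then $d(k+e)\ge\omega n/2$.
\item[(ii)] Let $\omega$ be admissible, $|k|>L_0$ and $k\notin K$. If $d(k)<|\Theta_1|/2$, then $|l|\ge N/2$ and $d(k)\ge|\Theta_1|/n$.
\end{itemize}
\end{Lem}

\begin{proof}
We may assume $l,j\ge0$, so that $\xi(k)\ge\omega l$.

(i) We have $\eta(k)=O(1/N)$ and $\xi(k)=2\omega l-\eta(k)\ge\omega N-o(1)$. Since $0<|e|<q$, the vector $e$ is not a multiple of $(q,p)$. Hence $|\eta(e)|\ge1/q-|\omega-\omega_1||e|=(1-o(1))/q$. It follows that $|\lambda_\omega(k+e)|\ge(1-o(1))\omega n$.

(ii) By assumption $\lambda_\omega(k)/\Theta_1\in(\frac12,\frac32)$. Put $a:=qj-pl$ and $z:=l/q-a\alpha$. Then
\begin{equation}\label{formula}
\eta(k)=\frac z{q\alpha},\qquad\lambda_\omega(k)=2\omega az+\frac{2\omega z^2}\alpha-\frac{z^2}{q^2\alpha^2}.
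\end{equation}
Moreover $l\equiv al'\pmod q$, so $z\in b^{-1}\Z$. We distinguish three cases.

If $a=0$, then $k=r(q,p)$ and $\lambda_\omega(k)=(\Theta_1+\zeta)r^2/n^2$. Thus $n/2<r<2n$ and $r\ne n$. Hence $l\ge N/2$ and
$$d(k)\ge|\Theta_1|(2n-1)/n^2-4|\zeta|\ge|\Theta_1|/n .$$

If $a\neq0$ and $l\le|a\alpha|q/2$, then $|\eta(k)|\ge1/(2q)$. Hence $\omega l/(2q)\le2|\Theta_1|$, which gives $l\le q$ and $\lambda_\omega(k)-\lambda_{\omega_1}(k)=O(n^{-2})$. Together with Lemma \ref{arith} this contradicts $d(k)<|\Theta_1|/2$.

If $a\ne0$ and $l>|a\alpha|q/2$, then $l\ge N/2$ and
$$|az|=|a\alpha|q\,|\eta(k)|\le|a\alpha|q\,\frac{2|\Theta_1|}{\omega l}\le1 .$$
By \eqref{formula}, $\lambda_\omega(k)=2\omega_1az+O(n^{-2})$. Since $az\in b^{-1}\Z$ and $b=o(n)$, \eqref{b} gives $d(k)\ge|\Theta_1|/n$.
\end{proof}

From now on $A:=\lambda_\omega-W_1$. We use the Banach algebra norm
$$\|h\|:=\sum_k(1+|k|/N)|\wh h(k)|,$$
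and the norms $\|\cdot\|_\pm$ built from $\lambda_\omega$, $W_1$, $K$ and $N$.

\begin{Lem}\label{G}
For any choice of admissible frequencies, Lemma \ref{inv} applies to $A$, and the limit operator is $A_0$. In particular $\Pi A$ has an inverse $G:X_-\to X_+$ of uniformly bounded norm. Moreover,
\begin{equation}\label{emb}
\|v\|_-\le C\sqrt n\,\|v\|,\qquad\|h\|\le C\sqrt n\,\|h\|_+,\qquad|\la v,h\ra|\le\|v\|_-\|h\|_+\qquad(h\in X_+).
\end{equation}
The same holds if the weight $1+|k|/N$ is replaced by $1$.
\end{Lem}

\begin{proof}
Let $k$ and $k+e$ be as in Section \ref{sec:lin}. By Lemma \ref{div}(ii) we have $d(k)\ge|\Theta_1|/n$ and $|k|d(k)\ge c\min\{|k|,q\}$. This gives \eqref{emb} and (N1). Together with \eqref{pair} and (S1), it also gives (N3) with $Z=Z_{\omega_0}$.

Take $R_i=q^{2/3}$. For $0<|e|\le R_i$, Lemma \ref{div} shows that
$$d(k)d(k+e)\ge\min\{\Theta_1^2/4,\ \omega|\Theta_1|/2\}\ge\Theta_0^2/9 .$$
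The second part of (N2) holds because $W_1$ is bounded in every $\cA^r$. Condition (N4) is checked as in Lemma \ref{first}.
\end{proof}

\section{The reduced functional}\label{sec:red}

Put
$$\sigma:=\frac1{\omega_0}\sqrt{\frac D\pi},\qquad
\gamma:=\frac12\chi_0+\frac38\rho_0=-\frac{\rho_0}8(1+4\tau_0),\qquad
\Gamma:=\Theta_0\la A_0^{-1}(l^2u_0),S_0\ra .$$
By (S3), $\gamma\ne0$. We first choose $\omega$. Recall that $n=q^4$ and $N=q^5$, so $n^{-3}=o(N^{-2})$ and $n/N\to0$.

\begin{Lem}\label{mode}
There are admissible frequencies $\omega$, real numbers $\mu$ and functions $\psi\in\phi+X_+$ such that $A\psi=\mu\phi$ and
\begin{gather}
N^2\mu\to\gamma\sigma^2-\Gamma,\label{mu}\\
\|\psi-\phi\|=O(1/n),\qquad\|S_1\psi^2-S_1\|_-=O(n^{-1/2}),\label{psi1}\\
|\la l^2u_1,\psi\ra|+|\la S_1,\psi\ra|+|\la S_1,\psi^3\ra|=O(n^{-3}).\label{psi2}
\end{gather}
\end{Lem}

\begin{proof}
Call a term \emph{negligible} if it is $O(q^{-r})$ for every $r$. The parts of $l^2u_1$, $W_1$ and $S_1$ with frequencies of modulus greater than $q^{1/2}$ are negligible. Let $V$ be the part of $W_1$ with frequencies $0<|e|\le q^{1/2}$.

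For any $\zeta$ satisfying \eqref{near}, let $\Delta_\zeta$ be the multiplier equal to $(\lambda_\omega-\Theta_1)^{-1}$ on $\{k+e:k\in K,\ 0<|e|\le q^{2/3}\}$ and to $0$ elsewhere. By Lemma \ref{div}(i), its size is $O(1/n)$, and $\Delta_\zeta-\Delta_0=O(|\zeta|/n^2)$. Put
$$\psi_\zeta:=\sum_{r=0}^4(\Delta_\zeta V)^r\phi,\qquad m(\zeta):=-\la V\psi_\zeta,\phi\ra .$$
The frequencies of $V\psi_\zeta$ lie within distance $5q^{1/2}$ of $K$. Hence, up to a negligible term,
\begin{equation}\label{approx}
A\psi_\zeta=(\zeta+m(\zeta))\phi-\Pi V(\Delta_\zeta V)^4\phi,
\end{equation}
and the last term is $O(n^{-4})$. Also $m(\zeta)-m(0)=O(n^{-3})$.

We claim that $m(0)=O(n^{-2})$. The term $r=0$ vanishes, since $\la V\phi^2\ra=0$. The terms $r\ge2$ are $O(n^{-2})$. The term $r=1$ is, up to sign,
$$\sum_e\frac{|\wh V(e)|^2}{\lambda_\omega(k_*+e)-\Theta_1}\qquad\text{with }\zeta=0 .$$
The denominators for $e$ and $-e$ have modulus at least $\omega n/2$, and their sum is $2\lambda_\omega(e)$. So the two terms add up to $O(|e|^2|\wh V(e)|^2n^{-2})$, which proves the claim.

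By the claim and \eqref{mesh}, we can choose admissible frequencies with
$$\zeta=-m(0)+(\gamma\sigma^2-\Gamma)N^{-2}+o(N^{-2}).$$
Put $\psi:=\psi_\zeta-G\Pi A\psi_\zeta$. Then $A\psi=\mu\phi$ for some $\mu$, and $\|\psi-\psi_\zeta\|=O(n^{-3})$ by \eqref{emb} and \eqref{approx}. Since
$$\la A(\psi-\psi_\zeta),\phi\ra=-\la W_1(\psi-\psi_\zeta),\phi\ra,$$
we obtain $\mu=\zeta+m(0)+O(n^{-3})$. This gives \eqref{mu}, and the first estimate in \eqref{psi1} is clear. All frequencies of $\psi_\zeta$ and $\psi_\zeta^3$ satisfy $|l|\ge N/2$, which gives \eqref{psi2}.

Finally, $\|S_1(\psi^2-\phi^2)\|_-=O(n^{-1/2})$ by \eqref{emb}. The frequencies of $\phi^2-1$ are $(\pm2nq,0)$, $(0,\pm2np)$ and the points of $2K$. Since $S_1$ is odd in $y_2$, it has mean zero. So, up to a negligible term, the frequencies of $S_1(\phi^2-1)$ have the form $k+e$ with $k$ in this list and $0<|e|\le q^{1/2}$. There $d\ge\omega n/2$, by Lemma \ref{div}(i) when $k\in2K$ and trivially otherwise. Thus $\|S_1(\phi^2-1)\|_-=O(n^{-1/2})$.
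\end{proof}

We look for solutions of \eqref{eqw} of the form $u=u_1+v$, where $v=s\psi+g$ and $g\in X_+$. We allow complex $s$ with $|s|\le2\sigma/N$, and extend the spaces and operators complex linearly. We have
$$\lambda_\omega u-f(u)=Av+\kappa l^2u_1-\cN(v),$$
where
$$\cN(v):=f(u_1+v)-f(u_1)-W_1v=\tfrac12S_1v^2+\tfrac16f'''(u_1)v^3+O(\|v\|^4).$$
The series converge in the norm $\|\cdot\|$, because $\|u_1\|\to\|u_0\|_0<r_0$.

\begin{Lem}\label{red}
For large $q$ there is a holomorphic function $g=g(s)$, real for real $s$, with $\|g\|_+=O(N^{-2})$ and
\begin{equation}\label{R}
\lambda_\omega u-f(u)=R(s)\phi,\qquad R(s)\in\mathbb{C}.
\end{equation}
Uniformly for $|s|\le2\sigma/N$,
\begin{align}
R(s)&=\gamma s(\sigma^2N^{-2}-s^2)+o(N^{-3}),\label{Rexp}\\
\la f'(u)\ra&=\Theta_1-\Gamma N^{-2}+\tfrac12(\chi_0+\rho_0)s^2+o(N^{-2}).\label{Texp}
\end{align}
\end{Lem}

By \eqref{R}, $R$ is the derivative of the reduced functional $s\mapsto\cJ_\omega(u_1+s\psi+g(s))$, which we regard as a function on $\cQ$.

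\begin{proof}
Equation \eqref{R} is equivalent to
\begin{equation}\label{fix}
g=G\Pi\big(\cN(s\psi+g)-\kappa l^2u_1\big).
\end{equation}
Fix $C_1>0$ and let $\|g\|_+\le C_1N^{-2}$. By \eqref{emb}, $\|g\|=O(\sqrt nN^{-2})$ and $\|v\|=O(1/N)$. Hence
$$\big\|\cN(v)-\tfrac12s^2S_1\psi^2\big\|_-\le C\sqrt n\big(N^{-1}\|g\|+N^{-3}\big)=O(nN^{-3})=o(N^{-2}).$$
By \eqref{psi1}, the right-hand side of \eqref{fix} equals
\begin{equation}\label{g}
G\Pi\big(\tfrac12s^2S_1-\kappa l^2u_1\big)+o(N^{-2})\qquad\text{in }X_+ .
\end{equation}
By \eqref{emb} its Lipschitz constant in $g$ is $O(n/N)$. So, if $C_1$ is large enough, it is a contraction of the ball. The fixed point is holomorphic in $s$, real for real $s$, and satisfies \eqref{g}. Since $N^2\kappa\to\Theta_0$, the last part of Lemma \ref{inv} gives
\begin{equation}\label{Sg}
\la S_1,g\ra=\tfrac12\chi_0s^2-\Gamma N^{-2}+o(N^{-2}).
\end{equation}
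By \eqref{psi1} and \eqref{emb}, $\la S_1\psi^2,g\ra$ has the same expansion.

Now pair \eqref{R} with $\psi$. Since $\la\phi,\psi\ra=1$ and $\la Av,\psi\ra=\la v,A\psi\ra=\mu s$, we obtain
\begin{align*}
R(s)={}&\mu s+\kappa\la l^2u_1,\psi\ra-\tfrac12s^2\la S_1,\psi^3\ra-\tfrac12\la S_1\psi,g^2\ra\\
&-s\la S_1\psi^2,g\ra-\tfrac16\la f'''(u_1)v^3,\psi\ra+O(N^{-4}).
\end{align*}
The second and third terms are $o(N^{-3})$ by \eqref{psi2}. The fourth is $O(nN^{-4})=o(N^{-3})$. Further, $v=s\phi+o(1/N)$ and $\la f'''(u_1)\phi^4\ra\to\frac94\rho_0$. Therefore
$$R(s)=(\mu+\Gamma N^{-2})s-\big(\tfrac12\chi_0+\tfrac38\rho_0\big)s^3+o(N^{-3}),$$
and \eqref{Rexp} follows from \eqref{mu}. Similarly,
$$\la f'(u)\ra=\Theta_1+s\la S_1,\psi\ra+\la S_1,g\ra+\tfrac12\la f'''(u_1)v^2\ra+O(N^{-3}).$$
This gives \eqref{Texp}, by \eqref{psi2}, \eqref{Sg} and $\la f'''(u_1)\phi^2\ra\to\rho_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
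By \eqref{Rexp}, $R$ has a real zero $s$ with $Ns\to\sigma$. Cauchy's estimates, applied to \eqref{Rexp} and \eqref{Texp}, show that at this zero
\begin{equation}\label{der}
N^2R'(s)\to-2\gamma\sigma^2\neq0,\qquad N\partial_s\la f'(u)\ra\to(\chi_0+\rho_0)\sigma .
\end{equation}
Let $u_2:=u_1+s\psi+g(s)$. It solves \eqref{eqw} at the rational frequency $\omega$. The quantities attached to it carry the index $2$.

\emph{Size and energy.} Clearly $\omega\to\omega_0$ and $\|u_2-u_0\|_0\to0$. Since $\|\cdot\|_1\le N\|\cdot\|$, we have
$$\|u_2-u_0-s\phi\|_1\le\|u_1-u_0\|_1+O(1/n)+O(\sqrt n/N)\to0 .$$
Moreover,
$$\|s\phi\|_1\to2\sigma\sqrt{1+\omega_0^2}\le2(1+\omega_0^{-1})\sqrt D .$$
The derivatives of $s\phi$ tend weakly to $0$ in $L^2$, so
$$H(\omega,u_2)=H(\omega_0,u_0)+\tfrac\pi2s^2(\omega^2N^2+n^2p^2)+o(1)\to H(\omega_0,u_0)+D .$$
Also $\la u_2,\phi\ra=s(1+o(1))\neq0$, so $\wh u_2(k_*)\ne0$.

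\emph{Condition (S1).} We have $W_2\to W_0$ in $\cA$. Since $\omega\to\omega_0$ and $\omega\ne\omega_0$, the denominator of $\omega$ tends to infinity. Hence $\sum_{Z_\omega}|\wh W_2|\to0$, and (S1) holds for large $q$.

\emph{Condition (S2).} Since $\|W_2-W_1\|=O(1/N)$, \eqref{emb} shows that $\Pi A_2:X_+\to X_-$ has an inverse $G_2$ with $\|G_2-G\|=O(n/N)$. This holds for both weights in Lemma \ref{G}. Differentiating \eqref{R} with respect to $s$, we see that $\psi_2:=\psi+g'(s)$ satisfies
$$A_2\psi_2=R'(s)\phi,\qquad\la\psi_2,\phi\ra=1 .$$
Let $h\in X$ and $A_2h=0$. Then $\lambda_\omega h\in\cA$. So $h-\la h,\phi\ra\psi_2$ belongs to the space $X_+$ with weight $1$, and $\Pi A_2$ annihilates it. Thus $h=\la h,\phi\ra\psi_2$. Since $R'(s)\neq0$, we conclude that $h=0$.

\emph{Condition (S3).} We have $\rho_2\to\rho_0\neq0$. Let $h:=G_2\Pi S_2$. Then $S_2-A_2h$ is a multiple of $\phi$, and $\la A_2h,\psi_2\ra=R'(s)\la h,\phi\ra=0$. Hence $S_2-A_2h=\la S_2,\psi_2\ra\phi$, and
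$$\chi_2=\la G_2\Pi S_2,S_2\ra+\frac{\la S_2,\psi_2\ra^2}{R'(s)} .$$
The first term tends to $\chi_0$ by Lemma \ref{inv}, because $\|S_2-S_1\|_-=O(\sqrt n/N)$. In the second term, $\la S_2,\psi_2\ra=\partial_s\la f'(u)\ra$. By \eqref{der},
$$\chi_2\to\chi_0-\frac{(\chi_0+\rho_0)^2}{2\gamma}=\chi_0+\frac{4\rho_0\tau_0^2}{1+4\tau_0},
\qquad\text{that is,}\qquad\tau_2\to\frac{\tau_0}{1+4\tau_0}.$$
This limit is positive, since $\tau_0\notin[-\frac14,0]$. So $(\omega,u_2)$ is a seed for large $q$.
\end{proof}

\section{Proof of Theorem \ref{Th1} and Theorem \ref{Th2}}\label{sec:proof}

It suffices to prove Theorem \ref{Th2}. If $u$ solves \eqref{eq} with the nonlinearity $M^{-2}f$ and is odd and $2\pi$-periodic in $x$, then $u(Mt,Mx)$ solves \eqref{eq} with the nonlinearity $f$. Its energy is $M^2$ times as large. We may therefore assume that $M=1$ and $4|f'(0)|<1$.

Fix $E>0$ and $0<\varepsilon<\min\{r_0/2,1/4\}$. There is a seed $(\omega^0,u^0)$ with
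$$|\omega^0-1|+\|u^0\|_0<\varepsilon,\qquad H(\omega^0,u^0)<E .$$
If $f'(0)=0$, this is Lemma \ref{start}. If $f'(0)\ne0$, take $(\omega^0,u^0)=(1,0)$. In this case $W=\Theta=f'(0)$ is not an integer, $\rho=f'''(0)$ and $\tau=-1$, so (S1)--(S3) hold.

Suppose that $(\omega^i,u^i)$ has been defined and $D_i:=E-H(\omega^i,u^i)>0$. Proposition \ref{step} with $D=\frac34D_i$ gives a seed $(\omega^{i+1},u^{i+1})$ such that
$$0<D_{i+1}<D_i/2,\qquad\|u^{i+1}-u^i\|_1\le6\sqrt{D_i},\qquad|\omega^{i+1}-\omega^i|+\|u^{i+1}-u^i\|_0<2^{-i-1}\varepsilon .$$
Here we have used $\omega^i>1/2$.

We use two different primes $q$ and $q'$ in the first two steps. The last increment above can be made as small as we like. So we can arrange that the two Fourier coefficients with $l=q^5$ and $l=(q')^5$ given by Proposition \ref{step} stay bounded away from $0$ in all later steps.

Since $\sum_i\sqrt{D_i}<\infty$, we have $u^i\to u$ in $\cA^1\subset C^1(\T^2)$ and $\omega^i\to\omega$, with
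$$|\omega-1|+\|u\|_0<2\varepsilon .$$
Passing to the limit in each Fourier coefficient gives $\lambda_\omega u=f(u)$. So $u(\omega t,x)$ is a periodic solution of \eqref{eq}. The smooth solutions $u^i(\omega^it,x)$ have the constant energies $E-D_i$, and they converge to it in $C^1$ on compact sets. Hence its energy is $E$ at all times.

The function $u$ has nonzero Fourier coefficients at two coprime positive values of $l$. Therefore the solution is nonstationary, and its minimal period is $2\pi/\omega$. Letting $\varepsilon\to0$ and passing to a subsequence, we obtain the sequence $(u_\nu)$. \hfill$\Box$

\appendix

\section{Seeds in the completely resonant case}\label{sec:app}

We start from the well-known limit problem for small solutions; cf. \cite{BP,GMP,BB}. Besides its nondegeneracy we need the sign of $\tau$, so we give the proof. In the next lemma all functions are odd and $2\pi$-periodic in one variable $\theta$.

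\begin{Lem}\label{duff}
There is a smooth function $P\ne0$ with $-P''=3\la P^2\ra P+P^3$ such that the operator
$$B:=-\partial_\theta^2-3\la P^2\ra-3P^2$$
is invertible and $\beta:=\la B^{-1}P,P\ra<-1/6$.
\end{Lem}

\begin{proof}
Minimize $\la (P')^2\ra$ subject to $\la P^4\ra+3\la P^2\ra^2=1$ and rescale. This gives a solution which is positive on $(0,\pi)$. It is concave there and symmetric about $\pi/2$. Put $I_r:=\la P^r\ra$, $m:=3I_2$ and $a:=\max P$. Concavity gives $I_2\ge a^2/3$, that is, $m\ge a^2$.

Write $P=a\sin\varphi$, where $\varphi$ increases from $0$ to $\pi$ together with $\theta$. The first integral of the equation becomes
$$(\varphi')^2=m+\tfrac12a^2(1+\sin^2\varphi).$$
Since $\varphi'$ has mean $1$, we get $m+a^2/2\le1$. Hence
$$a^2\le2/3,\qquad I_2\le1/3,\qquad m+3P^2\le8/3 .$$
The density $d\theta/d\varphi$ has mean $1$ and is a decreasing function of $\sin^2\varphi$. The ratio of its extreme values is at most $\sqrt{4/3}$. By this and Chebyshev's integral inequality,
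$$\tfrac{\sqrt3}2\cdot\tfrac12a^2\le I_2\le\tfrac12a^2,\qquad\tfrac{\sqrt3}2\cdot\tfrac38a^4\le I_4\le\tfrac38a^4 .$$
In particular $I_2^2/(2I_4)\ge1/4$ and $a^2I_2/I_4<2$.

The $r$-th eigenvalue of $B$ is at least $r^2-8/3$, and the first is negative because $BP=-2P^3$. So $B$ is invertible. The function $h:=P-(I_2/I_4)P^3$ is orthogonal to $P$ and satisfies $|h|\le|P|$. It is symmetric about $\pi/2$, so it is orthogonal to the second eigenfunction. Using $B^{-1}P^3=-P/2$, we obtain
$$\beta=-\frac{I_2^2}{2I_4}+\la B^{-1}h,h\ra\le-\frac14+\frac3{19}I_2\le-\frac14+\frac1{19}<-\frac16 .\qedhere$$
\end{proof}

\begin{Lem}\label{start}
If $f'(0)=0$, there are seeds $(\omega,u)$ with $\omega\to1$ and $\|u\|_1\to0$.
\end{Lem}

\begin{proof}
Let $\vs$ be the sign of $f'''(0)$. For $i\in\mathbb{N}$ put
$$\omega:=1+\vs/i,\qquad\kappa:=\omega^2-1,\qquad\delta:=(6\kappa/f'''(0))^{1/2}.$$
With $u=\delta U$, equation \eqref{eqw} becomes $\lambda_iU=f_i(U)$. Here $\lambda_i:=\lambda_\omega/\kappa$, and $f_i(U):=f(\delta U)/(\kappa\delta)\to U^3$ uniformly on every disc.

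On $\Lambda:=\{k:|l|=|j|\}$ we have $\lambda_i(k)=l^2$. Off $\Lambda$, either $k\in Z_\omega$ or $|\lambda_\omega(k)|\ge1/4$. Indeed, let $l,j\ge0$ and $l\ne j$. If $l\le i/2$, then $|\eta|\geq1/2$ and $\xi\ge1/2$. Otherwise $\eta\in i^{-1}\Z$ and $\xi\ge\omega i/2$. Distinct points of $Z_\omega\cup\{0\}$ are at distance at least $i$. Therefore (N0), and (N3) with $Z=\emptyset$, hold whenever $W_i\to W$ and $\la W\ra>0$.

Put $U_\infty:=P(y_1+y_2)-P(y_1-y_2)$ and $W:=3U_\infty^2$. By Lemma \ref{duff}, the Fourier coefficients of $l^2U_\infty$ and $U_\infty^3$ agree on $\Lambda$. So $\|\lambda_iU_\infty-f_i(U_\infty)\|_-\to0$ by dominated convergence.

The elements of $X$ with frequencies in $\Lambda$ have the form $Q(y_1+y_2)-Q(y_1-y_2)$ with $Q$ odd. On them the operator in \eqref{limit} acts as
$$Q\mapsto BQ-6\la P,Q\ra P .$$
It is invertible because $6\beta\ne1$. So (N4) holds, and $\la GU_\infty,U_\infty\ra=2\beta/(1-6\beta)$.

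Lemma \ref{cont} now gives solutions $U_i\to U_\infty$ in every $\cA^r$. We check that $(\omega,\delta U_i)$ is a seed for large $i$. Condition (S1) holds because $f'(\delta U_i)/\kappa\to W$ in $\cA$, $\kappa\to0$, and $Z_\omega$ escapes to infinity. Condition (S2) follows from Lemma \ref{inv} with $W_i=f_i'(U_i)$. Finally, the ratio $\chi/\rho$ is unchanged by the rescaling, and the rescaled $\rho$ tends to $6$. By Lemma \ref{inv},
$$\tau\to-1-\frac{36\la GU_\infty,U_\infty\ra}6=\frac{-1-6\beta}{1-6\beta}>0 .\qedhere$$
\end{proof}

\end{document}
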